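\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\head}[1]{\medskip\noindent{\bf\boldmath #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dwp}{d_{\rm WP}}

\title[The pants graph and Hausdorff dimension]{The pants graph and Hausdorff dimensions of quasi-Fuchsian limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D(X,Y)$ be the Hausdorff dimension of the limit set of the quasi-Fuchsian manifold $Q(X,Y)$. We express $2-D(X,Y)$, up to a bounded factor, as the lowest eigenvalue of an explicit quadratic form on a path in the pants graph. From this we obtain the optimal upper and lower bounds for $2-D(X,Y)$ in terms of Weil-Petersson distance, logarithmic factors included, on every surface of finite type. For the punctured torus the two bounds agree. Under pseudo-Anosov iteration we find the exact asymptotics of the dimension in terms of the geometry of the mapping torus.
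\end{abstract}

\maketitle

\section{Introduction}

A quasi-Fuchsian manifold $Q(X,Y)$ is determined by two Riemann surfaces, and one would like to read its invariants from them. Brock \cite{Br} did this for the volume of the convex core, which is comparable both to the Weil-Petersson distance $d=\dwp(X,Y)$ and to a distance in the pants graph. For the Hausdorff dimension $D(X,Y)$ of the limit set he deduced that
\begin{equation}\label{eq:brock}
\frac{c}{d^2}\le 2-D(X,Y)\le \frac{C}{d}
\end{equation}
when $d$ is large. The purpose of this paper is to determine where in this range the dimension lies. Volume counts the moves in a path of pants decompositions. The dimension turns out to record how those moves are arranged along the curves.

Let $S$ be a compact connected oriented surface of genus $g$ with $p$ boundary components, where $3g-3+p\ge1$. Unless we say otherwise, $c$ and $C$ are positive constants depending only on $S$, and $A\asymp B$ means $cB\le A\le CB$. No additive error is allowed. In the first three theorems we assume that $d$ exceeds a constant depending on $S$.

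\head{A quadratic form on a pants path.}
Let $G=(P_0,\dots,P_N)$ be a hierarchy path from a short pants decomposition of $X$ to one of $Y$ (see section~\ref{sec:model}). We call the step from $P_{i-1}$ to $P_i$ \emph{move $i$}. Each pair of pants that occurs along $G$ is created by one move and destroyed by another. We use an extra symbol $*$ for the creation of the pairs of pants of $P_0$ and for the destruction of those of $P_N$.

Fix one side of a curve occurring in $G$, or the inner side of a component of $\partial S$. Let $Y_1,\dots,Y_m$ be the pairs of pants that successively border it. Let $i_0$ be the move creating $Y_1$, and let $i_s$ be the move destroying $Y_s$. We call the sequence $\sigma=(i_0,\dots,i_m)$ a \emph{side} of length $m$. For $u\in\R^N$ put $u_*=0$ and define
\[
\E_\sigma(u)=\sum_{0\le s<t\le m}\frac{(u_{i_s}-u_{i_t})^2}{(t-s)^3},\qquad
\E(u)=\sum_\sigma\E_\sigma(u),\qquad
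\Lambda(G)=\min_{u\ne0}\frac{\E(u)}{\sum u_i^2}.
\]

\begin{theorem}\label{thm:formula}
We have $2-D(X,Y)\asymp\Lambda(G)$.
\end{theorem}

\head{Dimension and distance.}
Set $\kappa=|\chi(S)|$ if $g\ge1$ and $\kappa=|\chi(S)|-1$ if $g=0$. Put
\[
q=\frac{2^\kappa}{2^\kappa-1}.
\]
The optimal form of \eqref{eq:brock} is the following.

\begin{theorem}\label{thm:range}
If $S$ is closed, then
\[
\frac{c}{d^2}\le2-D(X,Y)\le C\,\frac{\log d}{d^{\,q}}.
\]
If $S$ has boundary, then
\[
c\,\frac{\log d}{d^2}\le2-D(X,Y)\le C\,\frac{\log d}{d^{\,q}}.
\]
Each of the four bounds is attained, up to a constant factor, along a sequence with $d\to\infty$. For every $s\in[q,2]$ there is such a sequence with $2-D\asymp d^{-s}\log d$, where the constants may also depend on $s$.
\end{theorem}

For the punctured torus and the four-times punctured sphere $q=2$, so
\[
2-D(X,Y)\asymp\frac{\log\dwp(X,Y)}{\dwp(X,Y)^2}.
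\]
On every other surface, Weil-Petersson distance does not determine the order of $2-D$.

For closed surfaces we can say exactly when the lower bound is attained. Let $d_{\mathcal C}$ be one more than the distance from $P_0$ to $P_N$ in the curve graph of $S$.

\begin{theorem}\label{thm:curve}
If $S$ is closed, then
\[
c\,\frac{\log(2+d/d_{\mathcal C})}{d^2}\le 2-D(X,Y)\le\frac{C}{d_{\mathcal C}^2}.
\]
In particular, $d^2(2-D)$ is bounded on a family of pairs $(X,Y)$ if and only if $d/d_{\mathcal C}$ is bounded on it.
\end{theorem}

\head{Iteration.}
Let $\psi$ be a pseudo-Anosov mapping class and $M_\psi$ its hyperbolic mapping torus. If $S$ is closed, let $\omega$ be the harmonic $1$-form on $M_\psi$ dual to the fiber, and put $e(\psi)=\int_{M_\psi}|\omega|^2$. Otherwise choose a horospherical torus $T$ in each cusp. Let $\omega_T$ be the parallel $1$-form on $T$ in the class dual to the fiber, and put $e(\psi)=\sum_T\int_T|\omega_T|^2$. This number depends only on the cusp shapes and the fiber class.

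\begin{theorem}\label{thm:iterate}
For any $X$ and $Y$, as $n\to\infty$,
\[
2-D(X,\psi^nY)\sim\frac{\pi^2e(\psi)}{2\vol(M_\psi)}\cdot
\begin{cases} n^{-2}&\text{if $S$ is closed,}\\[2pt]
n^{-2}\log n&\text{if $S$ has boundary.}\end{cases}
\]
\end{theorem}

For the monodromy of the figure-eight knot we have $e(\psi)=2\sqrt3$ and $\vol(M_\psi)=2.0298\ldots$, so $2-D\sim(8.42\ldots)\,n^{-2}\log n$.

\head{Outline of the proofs.}
By Sullivan's theorems \cite{Su1,Su2}, the bottom of the spectrum of $Q(X,Y)$ is
\begin{equation}\label{eq:sullivan}
\lambda_0=\inf_f\frac{\int|\nabla f|^2}{\int f^2}=D(2-D),
\end{equation}
where $1\le D<2$. So it is enough to study $\lambda_0$.

The manifold is assembled from one block for each move, one tube for each curve, and two ends. The ends impose a Dirichlet condition. The blocks around a tube are those listed by the sides of its curve. Extending a boundary wave of small frequency $\theta$ over the tube costs energy $\theta^2\log(1/|\theta|)$, and the kernel $(t-s)^{-3}$ has the same symbol. This gives Theorem~\ref{thm:formula}, after which Theorems~\ref{thm:range} and~\ref{thm:curve} are combinatorial. For Theorem~\ref{thm:iterate} we rescale the middle of the convex core to an interval and identify the limiting energy.

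\head{History and references.}
The inequalities \eqref{eq:brock} combine Brock's theorem with estimates of Burger and Canary \cite{BC} and of Canary \cite{Ca}.

The closest earlier work is that of Baik, Gekhtman and Hamenst\"adt \cite{BGH}. For closed mapping tori of volume $V$ they prove $\lambda_1\le CV^{-q}\log V$, and they give examples with $\lambda_1\ge cV^{-q}$. They credit an independent version to Lenzhen and Souto. The exponent $q$ and the use of nested subsurfaces in section~\ref{sec:examples} are theirs. They compare the thick part with a graph and then apply a comparison of Hamenst\"adt \cite{Ha}, which loses a factor $\log V$. The cited version of \cite{BGH} leaves open whether this factor occurs at the extreme exponent. Theorem~\ref{thm:formula} has no such loss, and Theorem~\ref{thm:range} shows that the factor does occur for quasi-Fuchsian manifolds.

The role of harmonic norms in abelian covers goes back at least to Phillips and Sarnak \cite{PS}. The logarithm produced by a cusp appears in work of Epstein \cite{Ep} and Franchi \cite{Fr}.

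Our results complete the analytic application in \cite{Br}. They do not replace its volume theorem. The first three rest on Brock's comparison of Weil-Petersson and pants distance, and on the model of Minsky \cite{Mi} and of Brock, Canary and Minsky \cite{BCM}.

\head{Plan of the paper.}
Section~\ref{sec:model} recalls hierarchy paths and the model. Theorem~\ref{thm:formula} is proved in section~\ref{sec:formula}. The inequalities of Theorems~\ref{thm:range} and~\ref{thm:curve} are proved in section~\ref{sec:bounds}, and the examples are built in section~\ref{sec:examples}. Section~\ref{sec:iterate} proves Theorem~\ref{thm:iterate}.

\section{Hierarchy paths and the model manifold}\label{sec:model}

A \emph{domain} is a connected essential subsurface $W\subseteq S$ other than an annulus or a pair of pants. We write $d_W$ for distance after projection to its curve graph $\mathcal C(W)$. We use the following results of Masur and Minsky \cite{MM1,MM2}.
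\begin{itemize}
\item The graph $\mathcal C(W)$ is Gromov hyperbolic, and a pseudo-Anosov map of $W$ has positive translation length on it.
\item (Bounded geodesic image.) If every vertex of a geodesic in $\mathcal C(W)$ meets a proper subdomain $Z$ essentially, then the geodesic has projection of diameter at most $C$ in $\mathcal C(Z)$.
\item (Distance formula.) Pants distance equals, up to bounded additive and multiplicative error, the sum of the distances $d_W$ that exceed any fixed large threshold. The errors depend on the threshold.
\end{itemize}

\head{Hierarchy paths.}
Given $X$ and $Y$, take the hierarchy from which the model in \cite{Mi} is built, and take a resolution of it. The underlying pants decompositions, with repetitions deleted, form a path $G=(P_0,\dots,P_N)$ in the pants graph. Here $P_0$ and $P_N$ have bounded length on $X$ and $Y$, and contain all sufficiently short curves on these surfaces. The path has the following properties, with $K=K(S)$; see \cite{MM2}, \cite[\S5]{Mi} and \cite[\S2]{BMM}.
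\begin{enumerate}
\item[(H1)] For each curve $\alpha$, the set of $i$ with $\alpha\in P_i$ is an interval.
\item[(H2)] The path $G$ is a uniform quasigeodesic.
\item[(H3)] Let $J(W)$ be the interval of those $i$ for which $P_i$ contains all nonperipheral components of $\partial W$. If $d_W(P_0,P_N)>K$, then $J(W)\ne\varnothing$. In that case $d_W(P_0,P_i)\le K$ for $i\le\min J(W)$, and $d_W(P_i,P_N)\le K$ for $i\ge\max J(W)$.
\item[(H4)] If $i\le j\le l$, then $d_W(P_i,P_j)+d_W(P_j,P_l)\le d_W(P_i,P_l)+K$ for every domain $W$.
\item[(H5)] Each $P_i$ contains a curve of the main geodesic of the hierarchy. There are at most $Kd_{\mathcal C}$ such curves.
\end{enumerate}
By (H2) and \cite[Thm.~1.1]{Br}, we have $N\asymp d$ once $d$ is large.

\head{The model.}
The Bilipschitz Model Theorem \cite{BCM} says that $Q(X,Y)$ is $C$-bi-Lipschitz to the model constructed in \cite[\S8]{Mi}. Its pieces are as follows.

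There is a \emph{block} $B_i$ for each move, isometric to one of two fixed compact manifolds with corners. Its boundary consists of the pairs of pants destroyed and created by the move, together with flat annuli of a fixed height and circumference. Two blocks are glued along a pair of pants when one creates it and the other destroys it.

There are two \emph{ends}, glued to the pairs of pants of $P_0$ and of $P_N$. An end consists of a funnel $\operatorname{int}S\times[0,\infty)$ with metric $e^{2t}\rho+dt^2$, and a collar of bounded thickness and bounded geometry attached at $t=0$. Here $\rho$ is the hyperbolic metric of $X$ or $Y$, rescaled so that its thin parts are flat cylinders. The boundary annuli of an end have the same circumference as those of a block, but may be arbitrarily tall.

There is a \emph{tube} for each curve $\alpha$ of $G$ and each component of $\partial S$. It is a hyperbolic tube about a closed geodesic in the first case, and a rank one cusp in the second. Its boundary is the flat torus or cylinder formed by the annuli homotopic to the curve.

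Cut the tall annuli into pieces whose height is comparable to the standard one. Label each annulus by the index of its block, or by $*$ if it lies in an end. Around the tube of $\alpha$, the labels then run forward through one side of $\alpha$ and backward through the other. The only difference is that a label $*$ may be repeated. Along a cusp they run through the single side, with infinitely many labels $*$ before and after it.

Along a ray of a funnel, a compactly supported function satisfies
\[
f(0)^2+2\int f^2e^{2t}\,dt=-2\int ff_t\,e^{2t}\,dt.
\]
Combining this with the Poincar\'e and trace inequalities on the collar, we get for each end $E$
\begin{equation}\label{eq:end}
\int_Ef^2+\int_{\partial E}f^2\le C\int_E|\nabla f|^2.
\end{equation}

\section{A combinatorial Laplacian}\label{sec:formula}

In this section we prove Theorem~\ref{thm:formula}. We begin with a single tube $U$, whose boundary consists of $m$ annuli. Let $\T=\R/m\Z$, or $\T=\R$ if $U$ is a cusp. Let $x\colon\partial U\to\T$ be the height function, scaled so that each annulus maps to a unit interval. We call its level curves \emph{longitudes}.

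For $h\in L^2(\T)$ put
\[
\|h\|_*^2=\int_\T\int_1^\infty\frac{(h(x+y)-h(x))^2}{y^3}\,dy\,dx.
\]
By Plancherel's theorem, this form weights the frequency $\theta$ by $\int_1^\infty|e^{i\theta y}-1|^2y^{-3}dy$. That weight is comparable to
\[
\varphi(\theta)=\begin{cases}\theta^2\log(e/|\theta|),&|\theta|\le1,\\ 1,&|\theta|\ge1.\end{cases}
\]
In particular $\|h\|_*\le C\|h\|_2$.

\begin{lem}\label{lem:tube}
Let $f$ be a compactly supported Lipschitz function on $U$, and let $\bar f\colon\T\to\R$ be its average over the longitudes of $\partial U$.
\begin{enumerate}
\item We have $\int_Uf^2\le\int_{\partial U}f^2+\int_U|\nabla f|^2$.
\item We have $\|\bar f\|_*^2\le C\int_U|\nabla f|^2$.
\item For $h\in H^1(\T)$, the function $h\circ x$ has an extension in $H^1(U)$ of energy at most $C(\|h\|_*^2+\|h'\|_2^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r$ be the radial coordinate, increasing toward $\partial U$. The volume density $\nu(r)$ is $\sinh r\cosh r$ in a tube and $e^{2r}$ in a cusp. In both cases $\nu'\ge2\nu$. Integration by parts gives
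\[
2\int_U f^2\le\int_{\partial U}f^2+2\int_U|ff_r|,
\]
and (1) follows.

Suppose $U$ has finite radius $R$. A meridian crosses every longitude, so $2\pi\sinh R\ge cm$. In particular $R\ge R_0$ for some $R_0(S)>0$. Put $z=e^{R-r}$ and $Z=e^{R-R_0/2}$, so that $Z-1\ge cm$. On $1\le z\le Z$ the metric is uniformly comparable to $(g_{\partial U}+dz^2)/z^2$. For a cusp this holds exactly, with $Z=\infty$. The energy on this region is therefore comparable to
\[
\int_1^Z\int_{\partial U}\bigl(|\nabla_{\partial U}f|^2+f_z^2\bigr)\,dA\,\frac{dz}z.
\]
Averaging over longitudes does not increase this integral. After averaging, it is comparable to the sum, or integral, over the Fourier modes $a(z)e^{i\theta x}$ of
\[
I_\theta(a)=\int_1^Z\bigl(\theta^2|a|^2+|a'|^2\bigr)\frac{dz}z.
\]
Every nonzero frequency satisfies $Z-1\ge c/|\theta|$.

To prove (2), let $a(1)=1$ and $0<|\theta|\le1$. Put $z_1=\min(Z,1+|\theta|^{-1/2})$. If $|a|\ge1/2$ on $[1,z_1]$, then
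\[
I_\theta(a)\ge\tfrac14\theta^2\log z_1\ge c\,\varphi(\theta).
\]
Otherwise the Cauchy-Schwarz inequality gives
\[
I_\theta(a)\ge\frac1{2z_1^2}\ge\frac{|\theta|}8\ge\frac{\varphi(\theta)}8.
\]
For $|\theta|\ge1$ we use $I_\theta\ge I_1\ge c$.

To prove (3), put $z_2=\min(Z,1+1/|\theta|)$ for $0<|\theta|\le1$, and $z_2=\min(Z,2)$ for $|\theta|\ge1$. Let $a$ fall linearly from $1$ to $0$ on $[1,z_2]$ and vanish afterwards. Then $I_\theta(a)\le C\varphi(\theta)$ in the first case, and $I_\theta(a)\le C\theta^2$ in the second. Extend each nonconstant mode of $h$ in this way, and extend the constant mode as a constant.
\end{proof}

Given $u\in\R^N$, let $v\colon\T\to\R$ be the step function that equals $u_i$ on each interval labelled $i$, and $0$ on each interval labelled $*$.

\begin{lem}\label{lem:sides}
We have $\|v\|_*^2\asymp\sum_\sigma\E_\sigma(u)$, where the sum is over the sides of the curve of $U$.
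\end{lem}

\begin{proof}
Regard $v$ as a periodic or finitely supported sequence. Then
\[
\|v\|_*^2\asymp\sum_{s<t}\frac{(v_s-v_t)^2}{(t-s)^3},
\]
where pairs are counted modulo the period. The sequence is a concatenation of arcs, and each arc is a side or a run of zeros. Call their endpoints \emph{junctions}. The pairs lying in a single arc contribute $\sum_\sigma\E_\sigma(u)$. It remains to bound the contribution of the other pairs.

For such a pair, let $s'$ and $t'$ be the first and last junctions in $[s,t]$. Then
\[
(v_s-v_t)^2\le3(v_s-v_{s'})^2+3(v_{s'}-v_{t'})^2+3(v_{t'}-v_t)^2.
\]
For fixed $s<s'$, the weights $(t-s)^{-3}$ with $t\ge s'$ sum to at most $2(s'-s)^{-2}$. By Hardy's inequality on each arc, the first terms contribute at most $C\sum(v_{s+1}-v_s)^2$. The same holds for the third terms.

The value at a junction is $u_b$ or $u_e$, where $b$ and $e$ create and destroy the curve. So the middle term vanishes unless $[s,t]$ contains a whole side $\sigma$. If $\sigma$ has length $l$, then $(u_b-u_e)^2\le l\,\E_\sigma(u)$. The pairs that enclose a given copy of $\sigma$ have total weight
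\[
\sum_{i,j\ge0}(l+i+j)^{-3}\le C/l.
\]
This bounds the middle terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
By \eqref{eq:sullivan} and the model theorem, it suffices to show that the bottom $\lambda$ of the spectrum of the model satisfies $\lambda\asymp\Lambda(G)$. Each move occurs in boundedly many sides, so testing on a coordinate vector gives $\Lambda(G)\le C$.

Let $f$ be Lipschitz with compact support. Write $E=\int|\nabla f|^2$, and let $u_i$ be the mean of $f$ on $B_i$. The Poincar\'e and trace inequalities give
\begin{equation}\label{eq:block}
\int_{B_i}(f-u_i)^2+\int_{\partial B_i}(f-u_i)^2\le C\int_{B_i}|\nabla f|^2.
\end{equation}
Together with \eqref{eq:end}, this shows that the sum of $\|\bar f-v\|_2^2$ over all tubes is at most $CE$. Lemma~\ref{lem:tube}(2) and Lemma~\ref{lem:sides} now give $\E(u)\le CE$. By \eqref{eq:end}, \eqref{eq:block} and Lemma~\ref{lem:tube}(1),
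\[
\int f^2\le C\sum u_i^2+CE\le C\bigl(\Lambda(G)^{-1}+1\bigr)E.
\]
Thus $\lambda\ge c\Lambda(G)$.

Conversely, let $u\in\R^N$. Set $f=0$ on the ends. On a pair of pants joining $B_i$ to $B_j$, set $f=(u_i+u_j)/2$. Extend $f$ over each block, using fixed cutoff functions, so that it is linear in the height on each annulus and equals $u_i$ on a fixed ball in $B_i$.

The moves that create and destroy a pair of pants are consecutive on a side. Hence the blocks carry energy at most $C\E(u)$. For the same reason, the boundary values $h\circ x$ on the tubes satisfy
\[
\sum\bigl(\|h-v\|_2^2+\|h'\|_2^2\bigr)\le C\E(u).
\]
By Lemma~\ref{lem:sides} and Lemma~\ref{lem:tube}(3), $f$ extends over the tubes with energy at most $C\E(u)$. Since $\int f^2\ge c\sum u_i^2$, we obtain $\lambda\le C\Lambda(G)$.
\end{proof}

\section{Bounding the dimension}\label{sec:bounds}

We now estimate $\Lambda(G)$. The lower bounds come from the fact that a side of length $m$ has resistance at most $Cm/\log(m+1)$.

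\begin{lem}\label{lem:resistance}
For real numbers $v_0,\dots,v_m$ with $m\ge1$,
\[
\max_{s,t}(v_s-v_t)^2\le\frac{Cm}{\log(m+1)}\,F,
\qquad\text{where}\quad F=\sum_{s<t}\frac{(v_s-v_t)^2}{(t-s)^3}.
\]
\end{lem}

\begin{proof}
Put $\Delta_j=\sum_i(v_{i+j}-v_i)^2$ and $l=\lfloor\sqrt m\rfloor$. Since $\sum_j\Delta_j/j^3=F$, some $j\le l$ satisfies $\Delta_j/j^2\le F/\log(l+1)$.

We can travel from $s$ to $t$ by at most $2j$ unit steps, together with steps of size $j$ in any chosen residue class modulo $j$. Averaging over the classes gives
\[
|v_s-v_t|\le2\sqrt{l\Delta_1}+\frac1j\sum_i|v_{i+j}-v_i|
\le2\sqrt{lF}+\sqrt{\frac{mF}{\log(l+1)}}.\qedhere
\]
\end{proof}

Let $\Sigma_i$ be the collection of sides of the curves of $P_i$ and of $\partial S$. It has $3|\chi(S)|$ members. Two sides facing the same pair of pants of $P_i$ share an entry, and so do the two sides of a curve. The union of $\Sigma_i$ is therefore connected. It contains move $i$ if $i\ge1$, and it contains $*$ if $i=0$.

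\head{The lower bound for surfaces with boundary.}
If $\partial S\ne\varnothing$, every $\Sigma_i$ contains $*$. Lemma~\ref{lem:resistance} gives $u_i^2\le C\E(u)N/\log N$. Summing over $i$, we get
\begin{equation}\label{eq:lowerpunctured}
\Lambda(G)\ge c\,N^{-2}\log N.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Let $t_0=0$, and let $t_{j+1}$ be the first index after $t_j$ for which $P_{t_{j+1}}$ shares no curve with $P_{t_j}$. Let $t_r$ be the last index so defined. By (H1), no two of the $P_{t_j}$ share a curve, so (H5) gives $r+1\le Kd_{\mathcal C}$. Consecutive $P_{t_j}$ are a bounded distance apart in $\mathcal C(S)$, as are $P_{t_r}$ and $P_N$. Hence $r+1\asymp d_{\mathcal C}$.

Put $t_{-1}=0$ and $t_{r+1}=N+1$. The sides in $\Sigma_{t_j}$ have length at most $m_j=t_{j+1}-t_{j-1}+1$, and $\sum m_j\le CN$. Move $t_{j+1}$ lies in both $\Sigma_{t_j}$ and $\Sigma_{t_{j+1}}$. Each $\Sigma_i$ shares a side with some $\Sigma_{t_j}$, and no side lies in two of the $\Sigma_{t_j}$. By Lemma~\ref{lem:resistance} and the Cauchy-Schwarz inequality,
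\[
u_i^2\le C\Bigl(\frac N{\log N}+\sum_{j=0}^r\frac{m_j}{\log(m_j+1)}\Bigr)\E(u)
\le\frac{CN\,\E(u)}{\log\bigl(2+N/(r+1)\bigr)}.
\]
For the last step, treat separately the terms with $m_j\le\sqrt{N/(r+1)}$. Summing over $i$ gives the lower bound.

For the upper bound we may assume $r\ge2$. Put $u_i=\min(j,r-j)$ for $t_j\le i<t_{j+1}$. Along any side this function has total variation at most $2$, and it is nonconstant on at most $Cr$ sides. A unit jump has energy at most $\sum_{a,b\ge0}(1+a+b)^{-3}<\infty$. Thus $\E(u)\le Cr$, while $\sum u_i^2\ge cr^3$.
\end{proof}

\head{The upper bound.}
Define
\[
\E_0(u)=\sum(u_b-u_e)^2,
\]
where the sum is over the pairs of pants along $G$, and $b$ and $e$ are the moves that create and destroy each one. In the notation of Lemma~\ref{lem:resistance} we have $\Delta_j\le j^2\Delta_1$. It follows that
\begin{equation}\label{eq:log}
\E(u)\le C\log N\cdot\E_0(u).
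\end{equation}
The next lemma is the analogue of the graph estimate in \cite{BGH}.

\begin{lem}\label{lem:width}
Let $T=\max_{u\ne0}\sum u_i^2/\E_0(u)$. Then $N\le CT^{1/q}$.
\end{lem}

\begin{proof}
Put $k=|\chi(S)|$, and note that $T\ge c$. Define the \emph{width} of an interval of moves to be $k$ minus the number of pairs of pants that persist through all its moves. Let $L_w$ be the greatest number of moves in an interval of width at most $w$. Every move destroys a pair of pants, and it destroys two if $g=0$. Thus $L_{k-\kappa}=0$.

Let $I$ be a nonempty interval of width at most $w$, and put $u_i=\operatorname{dist}(i,\Z\setminus I)$. Consider a pair of pants that is created or destroyed in $I$. Suppose it occurs in $l$ of the $|I|+1$ decompositions adjacent to the moves of $I$. Then it persists through $l-1$ of those moves, and these form an interval of width at most $w-1$. So $l\le L_{w-1}+1$.

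This pair of pants contributes at most $l^2$ to $\E_0(u)$, and the numbers $l$ add up to at most $k(|I|+1)$. Hence
\[
c|I|^3\le\sum u_i^2\le T\,k(|I|+1)(L_{w-1}+1).
\]
Therefore $L_w+1\le C\sqrt{T(L_{w-1}+1)}$. Applying this $\kappa$ times gives $N=L_k\le CT^{1-2^{-\kappa}}$.
\end{proof}

By \eqref{eq:log} and Lemma~\ref{lem:width}, $\Lambda(G)\le CN^{-q}\log N$. With \eqref{eq:lowerpunctured} and Theorem~\ref{thm:curve}, this proves the inequalities of Theorem~\ref{thm:range}.

\section{Extremal examples}\label{sec:examples}

In this section we realize the orders $d^{-s}\log d$ for $q\le s\le2$. The remaining assertion of Theorem~\ref{thm:range}, that $d^{-2}$ is attained on closed surfaces, will follow from Theorem~\ref{thm:iterate}.

\head{The construction.}
Let $W_1=S$ if $S$ has boundary. Otherwise let $W_1$ be the complement of a nonseparating annulus. Choose domains
\[
W_1\supset W_2\supset\dots\supset W_\kappa
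\]
so that $W_j\setminus W_{j+1}$ is a pair of pants containing a component $\alpha_j$ of $\partial W_j$. If $W_j$ has at least two boundary components, we remove a pair of pants containing two of them. If it has one, we remove a pair of pants containing it and having connected complement. The last domain $W_\kappa$ is a one-holed torus or a four-holed sphere. Let $\alpha_\kappa$ be any component of its boundary.

Let $P$ be a pants decomposition containing all the nonperipheral curves of the $\partial W_j$. Choose a mapping class $\phi_j$ that is supported on $W_j$ and pseudo-Anosov there. Then
\begin{equation}\label{eq:cobounded}
d_Z(P,\phi_j^nP)\le C\qquad\text{for all $n$ and all domains $Z\subsetneq W_j$.}
\end{equation}
Indeed, the orbit is a quasigeodesic in $\mathcal C(W_j)$. Only a bounded part of it lies near $\partial Z$, and bounded geodesic image applies to the rest.

Replace $\phi_j$ by a power that moves every vertex of $\mathcal C(W_j)$ a distance at least $L$. The constant in \eqref{eq:cobounded} is unchanged, and we take $L$ large in comparison with it. Given positive integers $n_1,\dots,n_\kappa$, define
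\[
g_\kappa=\phi_\kappa^{n_\kappa},\qquad g_j=\phi_j(g_{j+1}\phi_j)^{n_j}.
\]
Choose $X$ on which all curves of $P$ are very short, and let $Y=g_1X$. Then $P_0=P$ and $P_N=g_1P$.

For $j<\kappa$ and $1\le t\le n_j+1$, put $a_{j,t}=\phi_j(g_{j+1}\phi_j)^{t-1}$. The \emph{marked domains of level $j$} are the domains
\[
a_{1,t_1}\cdots a_{j-1,t_{j-1}}W_j,\qquad 1\le t_l\le n_l.
\]
They form a tree, in which a domain of level $j<\kappa$ has $n_j$ children in a natural order.

\begin{lem}\label{lem:projections}
For $L$ large, the following hold with $C$ independent of $L$ and of the $n_j$.
\begin{enumerate}
\item If $Z$ is not marked, then $d_Z(P_0,P_N)\le C$.
\item Suppose $W$ is marked, of level less than $\kappa$. Consider in $\mathcal C(W)$ the sequence formed by $P_0$, the boundaries of the children of $W$, and $P_N$. The distance from its first term grows by at least $L-C$ at each step. Consecutive terms are at most a constant $C(L)$ apart.
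\item If $W$ is marked, of level $\kappa$, then $Ln_\kappa-C\le d_W(P_0,P_N)\le C(L)n_\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove the corresponding statements for the pair $(P,g_jP)$ and the subdomains of $W_j$, by downward induction on $j$. The case $j=\kappa$ is immediate, since $W_\kappa$ has no proper subdomain.

Fix $j<\kappa$. Write $n=n_j$ and $a_t=a_{j,t}$, and put
\[
Y_t=a_tW_{j+1},\qquad P_t^-=a_tP,\qquad P_t^+=a_tg_{j+1}P,\qquad P_0^+=P.
\]
Each pair $(P_t^+,P_{t+1}^-)$ is a translate of $(P,\phi_jP)$, and $P_{n+1}^-=g_jP$. Let $x_0$ be a component of $\partial W_{j+1}$ that is nonperipheral in $W_j$, and let $x_t=a_tx_0$. Consecutive $x_t$ are at the same distance $d_{W_j}(x_0,\phi_jx_0)\ge L$.

By induction and \eqref{eq:cobounded}, $d_{Y_t}(x_{t-1},x_{t+1})\ge L-C$. By bounded geodesic image, a geodesic from $x_{t-1}$ to $x_{t+1}$ passes within distance $1$ of $x_t$. Now apply hyperbolicity to the broken geodesic through the $x_t$. The distance from $x_0$ grows by at least $L-C$ at each step, and each subpath is within Hausdorff distance $C$ of a geodesic with the same endpoints. This proves (2) for $W_j$.

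Let $Z\subsetneq W_j$. Choose $t\in[1,n]$ so that $x_t$ is nearest to $\partial Z$. Each of the geodesics from $x_0$ to $x_{t-1}$ and from $x_{t+1}$ to $x_{n+1}$ is either trivial or far from $\partial Z$. Bounded geodesic image and \eqref{eq:cobounded} give
\[
d_Z(P,P_t^-)\le C,\qquad d_Z(P_t^+,g_jP)\le C.
\]
If $Z$ lies in some $Y_s$, then $t=s$, and the inductive statements apply to $(P_t^-,P_t^+)$. Otherwise $Z$ meets $\partial Y_t$ essentially, because $W_j\setminus Y_t$ is a pair of pants. Both $P_t^-$ and $P_t^+$ contain $\partial Y_t$, so $d_Z(P_t^-,P_t^+)\le C$. This completes the induction.

Finally, a domain not contained in $W_1$ meets $\partial W_1$, which lies in both $P_0$ and $P_N$.
\end{proof}

Now fix $L$, and allow the constants to depend on it. Put $V_j=n_j\cdots n_\kappa$.

\begin{prop}\label{prop:example}
We have $N\asymp V_1$ and
\[
c\min_j\frac{\log(n_j+1)}{n_jV_j}\le\Lambda(G)\le C\,\frac{\log N}{n_1V_1}.
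\]
\end{prop}

\begin{proof}
We first describe $G$. Let $W$ be marked. By Lemma~\ref{lem:projections}, (H3) and (H4), the intervals $J(W')$ of its children are disjoint, lie in $J(W)$, and occur in order. During $J(W)$ the boundaries of all ancestors of $W$ are present, and they cut $S\setminus W$ into pairs of pants. So every move during $J(W)$ takes place in $W$.

If $W$ has level less than $\kappa$, call the intervals of moves in $J(W)$ before, between and after its children the \emph{gaps} of $W$. We claim that the ends of a gap have bounded distance in every domain $Z$.
\begin{itemize}
\item For unmarked $Z$, use Lemma~\ref{lem:projections}(1) and (H4).
\item For $Z=W$, use Lemma~\ref{lem:projections}(2) and (H3).
\item For an ancestor $Z$ of $W$, both ends contain $\partial W$.
\item For any other marked $Z$, the gap lies on one side of $J(Z)$, and (H3) applies.
\end{itemize}
By the distance formula and (H2), each gap has boundedly many moves. The same argument bounds the number of moves outside $J(W_1)$, and shows that $|J(W)|\asymp n_\kappa$ at level $\kappa$. Hence $|J(W)|\asymp V_j$ at level $j$, and $N\asymp V_1$.

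Call two moves \emph{adjacent} if one creates a pair of pants that the other destroys. We claim that each gap is connected under adjacency. Its ends are far apart in $\mathcal C(W)$, so every curve interior to $W$ at its start is removed during the gap. Every initial pair of pants in $W$ is therefore destroyed during the gap. Each move of the gap is joined, going backward, to a move that destroys an initial pair of pants. If two initial pairs of pants share an interior curve, the moves destroying them are joined along the two sides of that curve. This proves the claim.

Let $W$ have level $j$, and let $\sigma_W$ be the side facing $W$ of the corresponding translate of $\alpha_j$. Call the moves in the gaps of $W$, or all the moves of $J(W)$ if $j=\kappa$, the \emph{own moves} of $W$. If $j<\kappa$, then $\sigma_W$ meets every gap. It contains no move of a child $W'$, because the pair of pants $W\setminus W'$ persists through $J(W')$. If $j=\kappa$, it contains every own move. In either case $\sigma_W$ has at most $Cn_j$ entries during $J(W)$.

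The first own move of $W$ is adjacent to a move in the preceding gap of its parent. For $W_1$ it is joined to $*$ by boundedly many adjacencies. Let $b(W)$ be this move of the parent, or $*$. Lemma~\ref{lem:resistance} shows that every own move $i$ of $W$ satisfies
\[
(u_i-u_{b(W)})^2\le\frac{Cn_j}{\log(n_j+1)}\,\E^W(u).
\]
Here $\E^{W_1}=\E$. For $j>1$, $\E^W$ consists of the terms of $\E$ whose two indices lie among $b(W)$ and the moves of $J(W)$. The sum of $\E^W$ over the domains of one level is at most $\E$.

To estimate $u_i$, apply this inequality along the chain of ancestors of move $i$. A domain of level $j$ is used for at most $CV_j$ moves. The boundedly many moves outside $J(W_1)$ are joined to $*$ by boundedly many adjacencies. Hence
\[
\sum u_i^2\le C\sum_j\frac{n_jV_j}{\log(n_j+1)}\,\E(u),
\]
which is the lower bound.

For the upper bound, let $u=\min(t,n_1+1-t)$ on the moves of the $t$-th child of $W_1$ and of the gap after it. Let $u=0$ elsewhere. No pair of pants persists through a gap of $W_1$, so $\E_0(u)\le Cn_1$. Also $\sum u_i^2\ge cn_1^2V_1$. Now apply \eqref{eq:log}.
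\end{proof}

Given $s\in[q,2]$, put
\[
e_j=\max\bigl(0,\,s-2^{j-1}(s-1)\bigr).
\]
Then $e_1=1$ and $e_{j+1}=\max(0,2e_j-s)$. The condition $s\ge q$ says that $e_{\kappa+1}=0$. Take $n_j=\lceil R^{e_j-e_{j+1}}\rceil$ and let $R\to\infty$.

We have $N\asymp R$ and $n_jV_j\asymp R^{2e_j-e_{j+1}}$. The exponent here is at most $s$, with equality when $j=1$. Whenever equality holds, $n_j$ grows like a positive power of $R$. Proposition~\ref{prop:example} therefore gives $\Lambda(G)\asymp R^{-s}\log R$, as required.

\section{Iteration of a pseudo-Anosov map}\label{sec:iterate}

We conclude with the proof of Theorem~\ref{thm:iterate}. Write $Q_n=Q(X,\psi^nY)$. In this section constants may depend on $\psi$, $X$, $Y$ and the number $\delta$ below.

Let $M^0$ be the complement in $M_\psi$ of small horoball neighborhoods of the cusps, and let $\delta$ be the area of $\partial M^0$. If $S$ is closed, then $M^0=M_\psi$ and $\delta=0$. The lifts of a fiber cut the infinite cyclic cover $\widehat M^0$ into consecutive isometric pieces $\Omega_j$, $j\in\Z$. Let $Q_n^0$ be the complement in $Q_n$ of the cusp neighborhoods whose boundaries have the same circumferences as those of $\widehat M^0$.

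We use the convergence of double iteration. As $a,b\to\infty$, the manifolds $Q(\psi^{-a}X,\psi^bY)$ converge algebraically and geometrically to the infinite cyclic cover of $M_\psi$. See \cite{Th} and \cite[Ch.~3]{Mc}, and compare \cite{BB}.

\begin{lem}\label{lem:middle}
There are integers $a_n=o(n)$ and embeddings
\[
\Phi_n\colon\bigcup_{a_n\le j\le n-a_n}\Omega_j\longrightarrow Q_n^0
\]
that respect the cusp boundaries and whose local bi-Lipschitz constants tend to $1$. They can be chosen with the following property. Let $R_n$ be the complement in $Q_n^0$ of the images of the $\Omega_j$ with $a_n<j<n-a_n$. Then for large $n$ and all $f\in C_c^\infty(Q_n)$,
\begin{equation}\label{eq:rest}
\int_{R_n}f^2+\int_{R_n\cap\partial Q_n^0}f^2\le\log n\int_{Q_n}|\nabla f|^2.
\end{equation}
\end{lem}

\begin{proof}
Fix $\epsilon>0$. After a change of marking, $Q_n$ is $Q(\psi^{-j}X,\psi^{n-j}Y)$. So if $a$ is large and $a\le j\le n-a$, geometric convergence gives a marking-preserving embedding of a neighborhood of $\Omega_{j-1}\cup\Omega_j\cup\Omega_{j+1}$ into $Q_n$. Its lift is $C^\infty$-close to an isometry on a large compact set. After a small adjustment it respects the cusp boundaries.

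The isometries for $j$ and $j+1$ differ by one that nearly commutes with the generators of a fixed nonelementary group. It is therefore close to the identity. So the embeddings are $C^1$-close on their overlaps, and we can patch them with cutoff functions. The result $\Phi$ is locally $(1+\epsilon)$-bi-Lipschitz, and it is injective on any two consecutive pieces. The image of each fiber separates the two ends of $Q_n^0$, and the two adjacent pieces lie on opposite sides of it. By induction $\Phi$ is injective.

Let $r$ be the distance to the convex core. Outside the core, convexity gives $\Delta r\ge\tanh r$ in the sense of distributions. Hence $\operatorname{div}(\tanh r\,\nabla r)\ge1$ there. Multiplying by $f^2$ and integrating by parts, we get
\begin{equation}\label{eq:outside}
\int_{r>0}f^2\le4\int|\nabla f|^2.
\end{equation}

By Sullivan's theorem \cite{EM}, the boundary component of the core facing $X$ is uniformly bi-Lipschitz to $X$. This component and the first fiber in the image of $\Phi$ are thus images of homotopic maps of a fixed surface, with Lipschitz constants depending only on $a$. The geodesic homotopy between them has bounded tracks outside the cusps. Otherwise a fixed generating set would nearly preserve a long geodesic segment, contrary to the Margulis lemma. The homotopy covers the part of the core lying between the two surfaces. The same holds at the other end.

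It follows that the part of the core in $R_n$ lies within a distance $C(a)$ of the two extreme fibers. These fibers lie within a distance $C(a)$ of the complement of the core. The injectivity radius is bounded below on these neighborhoods. The Poincar\'e and trace inequalities, together with \eqref{eq:outside}, give \eqref{eq:rest} with a constant $C(a)$ in place of $\log n$. Finally, let $\epsilon\to0$ and $a=a_n\to\infty$ slowly enough.
\end{proof}

We identify the middle of $Q_n^0$ with its preimage under $\Phi_n$. This changes integrals by factors $1+o(1)$.

If $S$ has boundary, let $\omega$ be any smooth closed form on $M^0$ that is dual to the fiber and restricts to $\omega_T$ on each boundary torus. In either case let $h$ be a primitive of the lift of $\omega$ to $\widehat M^0$, so that $h=j+O(1)$ on $\Omega_j$. Put $\ell_n=1$ if $S$ is closed, and $\ell_n=\log n$ otherwise. By \eqref{eq:sullivan}, we must show that
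\begin{equation}\label{eq:goal}
\frac{n^2}{\ell_n}\,\lambda_0(Q_n)\longrightarrow\frac{\pi^2e(\psi)}{\vol(M_\psi)}.
\end{equation}
We write each cusp of $Q_n$ as $A\times[1,\infty)$, where $A$ is a flat cylinder. The energy of $f$ in the cusp is exactly
\begin{equation}\label{eq:cusp}
\int_1^\infty\int_A\bigl(|\nabla_Af|^2+f_z^2\bigr)\,dA\,\frac{dz}z.
\end{equation}

\head{Bounding the eigenvalue from above.}
Let $\eta\in C_c^\infty(0,1)$, and put $f=\eta(h/n)$ on the middle of $Q_n^0$. Extend it by zero to the rest of $Q_n^0$. By periodicity,
\[
\int_{Q_n^0}f^2\sim n\vol(M^0)\int\eta^2,\qquad
\int_{Q_n^0}|\nabla f|^2\sim\frac1n\int_{M^0}|\omega|^2\int\eta'^2.
\]
Extend $f$ into the cusps as $f(\cdot)\,\chi(z/n)$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. By \eqref{eq:cusp}, the cusps carry energy
\[
(1+o(1))\,e(\psi)\,\frac{\log n}n\int\eta'^2.
\]
In both cases the total energy is asymptotic to $e(\psi)\ell_nn^{-1}\int\eta'^2$. Optimizing over $\eta$ and letting $\delta\to0$ gives the upper bound in \eqref{eq:goal}.

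\head{Bounding the eigenvalue from below.}
Choose $f_n\in C_c^\infty(Q_n)$ with $\int f_n^2=n$ and with energy $E_n\sim n\lambda_0(Q_n)$. By the upper bound, $E_n\le C\ell_n/n$.

Let $u_j$ be the mean of $f_n$ on $\Omega_j$ for $a_n\le j\le n-a_n$, and put $u_j=0$ for other $j$. Define $w_n(t)=u_{\lfloor nt\rfloor}$. We claim that every subsequence has a further subsequence along which $w_n$ converges in $L^2$ to some $w\in H_0^1(0,1)$, and
\begin{equation}\label{eq:liminf}
\liminf\frac{nE_n}{\ell_n}\ge e(\psi)\int w'^2.
\end{equation}

Suppose first that $S$ is closed. The Poincar\'e inequality on consecutive pieces gives $\sum(u_{j+1}-u_j)^2\le C/n$, where the sum is over $a_n\le j<n-a_n$. The two extreme values tend to zero by \eqref{eq:rest}. This gives the convergence of $w_n$.

For $\eta\in C_c^\infty(0,1)$, consider the vector field $V=n^{-1}\eta(h/n)\nabla h$ on $\widehat M^0$. Since $h$ is harmonic, $\operatorname{div}V=n^{-2}\eta'(h/n)|\nabla h|^2$. The inequality $|\nabla f_n|^2\ge2\langle\nabla f_n,V\rangle-|V|^2$ gives
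\[
(1+o(1))\,nE_n\ge-\frac1n\int\bigl(2f_n\,\eta'(h/n)+\eta(h/n)^2\bigr)|\nabla h|^2.
\]
The right side tends to $e(\psi)\int(2w'\eta-\eta^2)$. Letting $\eta\to w'$ in $L^2$ proves \eqref{eq:liminf}.

Now suppose that $S$ has boundary. By \eqref{eq:cusp} there is a height $z_n\in[1,n/\log n]$ with
\begin{equation}\label{eq:height}
\sum_A\int_A|\nabla_Af_n(\cdot,z_n)|^2\le\frac{E_n}{\log(n/\log n)}.
\end{equation}
By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq:close}
\int_A\bigl(f_n(\cdot,z_n)-f_n(\cdot,1)\bigr)^2\le z_n^2E_n=o(n).
\end{equation}

Let $c_A$ be the circumference of $A$, and let $s_A$ be the slope of $h$ on the corresponding component of $\partial\widehat M^0$. Then $\sum_Ac_As_A=e(\psi)$. Choose the Euclidean height $x$ on $A$ so that $s_Ax=h+o(n)$ along the middle. Let $w_{n,A}(t)$ be the average of $f_n(\cdot,z_n)$ over the circle $x=nt/s_A$. Then \eqref{eq:height} gives
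\begin{equation}\label{eq:rescaled}
\sum_Ac_As_A\int_\R (w_{n,A}')^2\le(1+o(1))\frac{nE_n}{\log n}\le C.
\end{equation}

Consider the step function on $A$ that equals $u_j$ along $\Omega_j$ and vanishes outside the middle. By the trace inequality on the pieces and \eqref{eq:rest}, it is within $o(\sqrt n)$ of $f_n(\cdot,1)$ in $L^2(A)$. By \eqref{eq:close} the same is true for $f_n(\cdot,z_n)$. By \eqref{eq:height} it is also true for the circle averages of $f_n(\cdot,z_n)$.

The functions $w_{n,A}$ are therefore bounded in $H^1(\R)$, and in particular they are equicontinuous. Along a subsequence they and $w_n$ all converge in $L^2$ to one function $w\in H^1(\R)$, which vanishes outside $[0,1]$. Lower semicontinuity in \eqref{eq:rescaled} proves \eqref{eq:liminf}.

It remains to compare $\int w^2$ with the normalization of $f_n$. The Poincar\'e and trace inequalities on the pieces, with \eqref{eq:rest}, give
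\[
\frac1n\int_{Q_n^0}f_n^2\to\vol(M^0)\int w^2,\qquad
\frac1n\int_{\partial Q_n^0}f_n^2\to\delta\int w^2.
\]
Applying Lemma~\ref{lem:tube}(1) to the cusps, we find that $1\le(\vol(M^0)+\delta)\int w^2$. Since $\int w'^2\ge\pi^2\int w^2$, inequality \eqref{eq:liminf} yields
\[
\liminf\frac{n^2}{\ell_n}\,\lambda_0(Q_n)\ge\frac{\pi^2e(\psi)}{\vol(M^0)+\delta}.
\]
Letting $\delta\to0$ proves \eqref{eq:goal}, and with it Theorem~\ref{thm:iterate}. \qed

\end{document}
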